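\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{\roman{enumi})}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[The Hilbert--Kamke problem on shells]{The Hilbert--Kamke problem on the shells of a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{integral quadratic forms, spherical designs, Weyl sums}
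\begin{abstract}
We prove an asymptotic formula for the number of $k$-tuples of vectors of norm $N$, in a positive definite lattice of rank at least $4$, whose moments up to a given degree are prescribed. It follows that every large shell with locally primitive vectors contains a spherical design of given strength and of a size independent of the shell.
\end{abstract}
\maketitle

The Hilbert--Kamke problem asks for $k$ integers whose first $d$ power sums have prescribed values. For large $k$ the circle method counts the solutions, and it also applies to vectors that range over a box in $\Z^n$, see \cite{ack,ppw}. The estimates behind these results use that the variables can be translated. This is no longer possible if all vectors must lie in one shell $\{x\in\Z^n\mid Q(x)=N\}$ of a positive definite form $Q$. When the prescribed moments are those of the sphere, the solutions are then spherical designs in the sense of \cite{dgs}. The existence of such designs with rational points, asked for by Bannai and by Cui, Xia and Xiang \cite{cxx}, has recently been proved by Misawa, Sawa and \v Spiranec \cite{mss}; see also \cite{chy} for the circle. In their constructions the shell is produced along with the design, and control of the denominators is among the questions raised in \cite[Problem 5.8]{mss}. Here the shell is given. For all $n\ge4$, all $d$ and all $k\ge k_1(n,d)$ we prove the asymptotic formula for the Hilbert--Kamke problem on a shell and deduce a local--global principle. In particular, for a suitable $k$ every sufficiently large $N$ that is locally primitively represented by $Q$ has a $d$-design of $k$ points in its shell.

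The main step is a Weyl inequality for sums over a shell. For linear phases such an estimate comes from Kloosterman's method, see Magyar \cite{magyar}. For higher degree, differencing on a sphere uses up a dimension at each step; for spheres over finite fields the estimate of Sun \cite{sun} requires $n\ge d+13$. We obtain a power saving in every degree as soon as $n\ge 4$. Like Ellenberg and Venkatesh \cite{ev} we let the stabilizer of a vector act at an auxiliary prime where it is isotropic. We then compare nearby generic points under unipotent flows, a technique of Margulis and Ratner that was made effective by Einsiedler, Margulis and Venkatesh \cite{emv}.

\vspace{3mm}
Throughout, $Q$ is a positive definite integer valued quadratic form on $\Lambda=\Z^n$ with $n\ge4$, and $\Delta$ is the determinant of $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$. We fix $d\ge1$. For a positive integer $N$ we put
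$$S_N=\{x\in\Lambda\mid Q(x)=N\},\qquad R=\sqrt N,\qquad V=R^{n-2};$$
the divisor bound gives $|S_N|\ll VN^\eps$. Implied constants may depend on $Q,d,k,\eps$, but exponents written $O(1)$ depend only on $n$ and $d$. We write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the distance to the nearest integral point, $e(t)=e^{2\pi it}$, and $\psi_p$ for the character of $\Q_p/\Z_p$ that agrees with $e$ on $\Z[1/p]$.

Let $W_j$ be the module of homogeneous polynomials of degree $j$ with integral coefficients that are harmonic for $Q$. We join bases of $W_1,\dots,W_d$ to a vector $F=(F_1,\dots,F_D)$, with $F_i(x)=x_i$ for $i\le n$. The degree of $F_i$ is $j_i$, the part of $F$ of degree $j$ is $F^{(j)}$, and $J=\sum_ij_i$. On $S_N$ every polynomial of degree $\le d$ is a linear combination of $1,F_1,\dots,F_D$. To prescribe all moments of degree $\le d$ of $k$ vectors of norm $N$ therefore means to solve
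\begin{equation}\label{system}
Q(x_1)=\dots=Q(x_k)=N,\qquad F(x_1)+\dots+F(x_k)=m
\end{equation}
for a given $m\in\Z^D$. The associated exponential sums are
$$E(\alpha)=\sum_{x\in S_N}e(\alpha\cdot F(x))\quad(\alpha\in\R^D),\qquad E_1(\xi)=\sum_{x\in S_N}e(\xi\cdot x)\quad(\xi\in\R^n).$$

Let $\sigma_\infty$ be the measure $dy/dQ$ on the real ellipsoid $Q(y)=1$. Let $\sigma_p$ be the measure on $\Z_p^n$ given on compact open sets by
$$\sigma_p(U)=\lim_{r\to\infty}p^r\vol\{x\in U\mid Q(x)\equiv N\bmod p^r\}.$$

\begin{definition}
The integer $N$ is \emph{admissible} if for every prime $p$ it is the norm of a primitive vector of $\Z_p^n$. For such $N$ let $\mu_\infty,\mu_p$ be the probability measures proportional to $\sigma_\infty,\sigma_p$.

\vspace{2mm}
We denote by $r_k(N,m)$ the number of solutions of \eqref{system} in $\Lambda$. The \emph{local density} at $p$ is
$$\delta_p(m)=\lim_{r\to\infty}p^{rD}\mu_p^k\{F(x_1)+\dots+F(x_k)\equiv m\bmod p^r\},$$
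and $\delta_\infty$ is the continuous density on $\R^D$ of the distribution of $F(y_1)+\dots+F(y_k)$ under $\mu_\infty^k$, provided these exist. We put $m_N=(m_iR^{-j_i})_i$.

\vspace{2mm}
A nonempty subset of $S_N$ is a \emph{$d$-design} if the sum of $F$ over it is $0$.
\end{definition}

{\it Remark.} By Hensel's lemma $\sigma_p(\Z_p^n)$ is bounded from above uniformly in $p$ and $N$, and from below if $N$ is admissible. It equals $1+O(p^{-2})$ for $p\nmid2\Delta N$, see \cite{ki}. Hence $\prod_p\sigma_p(\Z_p^n)$ is $\ll N^\eps$, and $\gg N^{-\eps}$ for admissible $N$. Admissibility depends only on $N$ modulo $(2\Delta)^3$.

\begin{lemma}\label{linear}
\begin{enumerate}
\item Let $1\le M\le R$. Then $E_1(\xi)\ll VN^\eps M^{-1/2}$ unless there is a positive integer $q\le M$ with $\|q\xi\|\le M^2/R$.
\item For $b\in\Z^n$, $1\le q\le R^{1/10}$ and $|\eta|\le R^{1/10}$ one has
$$E_1\Bigl(\frac bq+\frac\eta R\Bigr)=V\int e(\eta\cdot y)\,d\sigma_\infty\ \prod_p\int\psi_p\Bigl(\frac{b\cdot x}q\Bigr)\,d\sigma_p+O(VR^{-1/5}).$$
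In particular $|S_N|\gg VN^{-\eps}$ for large admissible $N$.
\item If $p\nmid2\Delta N$ is a prime with $p\le R^{1/(5n)}$, each residue class modulo $p$ contains $O(VN^\eps p^{1-n})$ vectors of $S_N$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Kloosterman's method as in \cite[Chapter 20]{ik}. For sums of squares, formula \eqref{approx} below is due to Magyar \cite{magyar}.

Write $q=q_0q_1$, where $q_1$ is the largest divisor of $q$ prime to $2\Delta$, and put $\omega(q)=(q_0\gcd(q_1,N))^{1/2}$. Then $\sum_{q\le X}\omega(q)\ll XN^\eps$. If $l\in\Z^n$ and $a$ runs over the units modulo $q$ whose inverse lies in a given interval, then
\begin{equation}\label{kloosterman}
q^{-n}\sum_a\sum_{b\bmod q}e\Bigl(\frac{a(Q(b)-N)+l\cdot b}q\Bigr)\ll q^{-(n-1)/2+\eps}\omega(q).
\end{equation}
Indeed, after completion the double sum splits into two factors. The factor modulo $q_0$ is $O(q_0^{n/2+1})$ by the bound for Gauss sums. The other has the absolute value of $q_1^{n/2}$ times a Kloosterman or Sali\'e sum modulo $q_1$, to which Weil's bound applies. Let $A_q(l)$ be the left side of \eqref{kloosterman} when $a$ runs over all units.

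Now $E_1(\xi)$ is the integral of $\sum_xe(\tau(Q(x)-N)+\xi\cdot x)$ over a horizontal segment of length $1$ at height $1/N$. We dissect it by the Farey fractions of order $\lfloor R\rfloor$ and write $\tau=a/q+z$ with $z=t+i/N$. The arc at $a/q$ contains $|t|\le1/(2qR)$ and is contained in $|t|\le1/(qR)$. For fixed $q$ and $t$, the numerators $a$ that occur are those whose inverse lies in an interval. Poisson summation modulo $q$ produces the sums \eqref{kloosterman} multiplied by $e(-Nz)I(t,\xi-l/q)$, where for some $c>0$
$$I(t,\eta)=\int_{\R^n}e(zQ(y)+\eta\cdot y)\,dy\ll|z|^{-n/2}\exp\Bigl(-\frac{c|\eta|^2}{N|z|^2}\Bigr).$$
Let $l_q$ be an integral point nearest to $q\xi$. On the arc we have $q^2N|z|^2\le2$, so both
$$\int_{|t|\le1/(qR)}\sum_{l\ne l_q}|I(t,\xi-l/q)|\,dt\quad\text{and}\quad\int_{|t|\ge1/(2qR)}|I(t,\xi-l_q/q)|\,dt$$
are $O((qR)^{n/2-1})$. We may thus keep only $l=l_q$, use all units $a$, and integrate over all real $t$; by \eqref{kloosterman} the total error is $O(R^{(n-1)/2+\eps})$. Fourier inversion gives
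\begin{equation}\label{approx}
E_1(\xi)=V\sum_{q\le R}A_q(l_q)\,\hat\sigma_\infty\bigl(R(\xi-l_q/q)\bigr)+O(VR^{-1/2+\eps}),
\end{equation}
where $\hat\sigma_\infty(\eta)=\int e(\eta\cdot y)\,d\sigma_\infty\ll(1+|\eta|)^{-1}$. The terms with $q>M$ contribute $O(VN^\eps M^{-1/2})$, and i) follows.

For ii) denote the summation variable in \eqref{approx} by $s$. The terms with $s>R^{1/2}$ contribute $O(VR^{-1/4+\eps})$. For the other terms either $l_s=sb/q$, or $sb/q\notin\Z^n$ and $R|\xi-l_s/s|\gg R^{2/5}$. Up to the stated error we get $V\hat\sigma_\infty(\eta)$ times the absolutely convergent series $\sum_sA_s(sb/q)$, taken over all $s$ with $sb/q\in\Z^n$. If $q\mid L$, the terms with $s\mid L$ add up to
$$L^{1-n}\sum_{x\bmod L,\ Q(x)\equiv N}e(b\cdot x/q),$$
so the series equals the product in ii). Finally iii) follows from ii) with $q=p$ and $\eta=0$, since $\sigma_p$ gives mass at most $p^{1-n}$ to a class modulo $p$.
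\end{proof}

For admissible $N$ we put
$$\nu_\infty(\beta)=\int e(\beta\cdot F(y))\,d\mu_\infty,\qquad\nu_p(a/q)=\int\psi_p(a\cdot F(x)/q)\,d\mu_p.$$

\begin{lemma}\label{major}
Let $N$ be admissible and $\alpha_i=a_i/q+\beta_iR^{-j_i}$, where $a\in\Z^D$ and $q,|\beta|\le N^{1/(40n)}$. Then
$$E(\alpha)=|S_N|\,\nu_\infty(\beta)\prod_p\nu_p(a/q)+O(VR^{-1/10}).$$
\end{lemma}
\begin{proof}
Suppose first only that $q,|\beta|\le P$. We expand $e(a\cdot F(x)/q)$ into characters modulo $q$. We multiply $e(\beta\cdot F(y))$ by a fixed smooth cutoff function that is $1$ on the ellipsoid $Q(y)=1$, and expand it into a Fourier series on a fixed cube. For $x\in S_N$ this gives
\begin{equation}\label{expansion}
e(\alpha\cdot F(x))=\sum_{b\bmod q}\sum_\eta c_bc'_\eta\,e\Bigl(\Bigl(\frac bq+\frac\eta R\Bigr)\cdot x\Bigr),
\end{equation}
where $\eta$ runs over a fixed lattice, $|c_b|\le1$, and $c'_\eta\ll_A(1+|\eta|/P)^{-A}$ for every $A$.

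For $P=N^{1/(40n)}$ the terms with $|\eta|>R^{1/10}$ are negligible. We apply Lemma \ref{linear} ii) to the others, with total error $O(P^{2n}VR^{-1/5})$, and sum the two expansions again under the integrals. The case $b=\eta=0$ of that lemma identifies the constant factor with $|S_N|$.
\end{proof}

\vspace{3mm}
We now introduce the auxiliary prime. Let $x_0\in S_N$, and let $p\nmid2\Delta N$ be a prime that is large in terms of $Q$ and $d$. Put
$$G=SO_Q(\Q_p),\qquad K=SO_Q(\Z_p),\qquad\Gamma=SO_Q(\Z[1/p]).$$
Let $H$ be the stabilizer of $x_0$ in $G$, let $H^+\subseteq H$ be the image of its spin group, and put $K_H=K\cap H$. The principal congruence subgroups $K(p^r)$ and $K_H(p^r)$ have indices $\asymp p^{r\dim G}$ and $\asymp p^{r\dim H}$, where $\dim G-\dim H=n-1$. By Witt's theorem $K$ is transitive on the vectors of norm $N$ in $\Z_p^n$.

The set $\tilde\Omega=\{g\in G\mid gx_0\in\Z[1/p]^n\}$ is a countable union of cosets $gH$. We give each coset the Haar measure with $\vol(K_H)=1$ and put
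$$\Omega=\Gamma\backslash\tilde\Omega,\qquad Y=\tilde\Omega\cap K.$$
The group $H$ acts on $\Omega$ from the right and preserves the measure. The map $g\mapsto gx_0$ sends $Y$ onto $S_N$ with fibres of measure $1$, and $Y\to\Omega$ is at most $|SO(\Lambda)|$ to one. For a function $\varphi$ on $Y$ we define a function on $\Omega$ by
$$\varphi^\natural(g)=\sum_{\gamma\in\Gamma,\ \gamma g\in K}\varphi(\gamma g).$$
Then $\int_\Omega\varphi^\natural=\int_Y\varphi$ and $\sup|\varphi^\natural|\ll\sup|\varphi|$. All implied constants below are independent of $p$.

\begin{lemma}\label{orbits}
The space $\Omega$ has volume $O(VN^\eps)$ and consists of $O(N^\eps)$ orbits of $H^+$.
\end{lemma}
\begin{proof}
The double cosets $\Gamma gK$ correspond to distinct proper classes of lattices $\Z[1/p]^n\cap g\Z_p^n$ in the genus of $\Lambda$. The measure of $\tilde\Omega\cap gK$ is the number of vectors of norm $N$ in that lattice. This gives the first assertion.

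Call $g,g'\in\tilde\Omega$ related if $g'x_0\in SO(\Lambda_\ell)gx_0$ for all primes $\ell\ne p$. For $\ell\nmid2\Delta$ the group $SO(\Lambda_\ell)$ is transitive on the primitive vectors of a given norm. For $\ell\mid2\Delta$ it has a bounded number of orbits on them, because by Hensel's lemma two such vectors are conjugate once they are congruent modulo a fixed high power of $\ell$. Allowing for the content of the vector, we get $O(N^\eps)$ classes of related elements.

Fix $g$, put $U=(gx_0)^\perp\subseteq\Q^n$, and let $K'\subseteq\prod_{\ell\ne p}SO_U(\Q_\ell)$ be the stabilizer of the $\Lambda_\ell$. By Witt's theorem the number of $H^+$-orbits in the class of $g$ is at most the cardinality of
$$SO_U(\Q)\backslash SO_U(\A_f)/K'\,gH^+g^{-1}.$$
The space $U$ has dimension $\ge3$ and is isotropic at $p$. By strong approximation \cite{om} the spinor norm therefore embeds this set into a quotient of $\prod_{\ell\mid2p\Delta N}\Z_\ell^\times/(\Z_\ell^\times)^2$, which has $O(N^\eps)$ elements.
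\end{proof}

Choose an orthogonal basis of the unimodular lattice $x_0^\perp\cap\Z_p^n$. Any three basis vectors span a lattice $T$ similar to $(\mathfrak{sl}_2(\Z_p),\det)$. This gives a homomorphism $SL_2(\Q_p)=\Spin_T\to H^+$ that is defined over $\Z_p$. Let $X_+,X_-$ be the standard nilpotent elements of its Lie algebra. We denote by $\cX$ the set of all $\Ad(\exp aX_-)X_+$, for $a=0,\dots,2d$ and all these $T$.

For $X\in\cX$ put $u_X(t)=\exp(tX)$. For a ball $B\subseteq\Q_p$ let $A_{X,B}f(g)$ be the mean of $f(gu_X(t))$ over $t\in B$. Finally let $\pi f(g)$ be the mean of $f$ over the $H^+$-orbit of $g$ in $\Omega$.

\begin{lemma}\label{ergodic}
There is $\vartheta=\vartheta(n)>0$ with the following property. If $f\in L^2(\Omega)$ is invariant under $K_H(p^r)$ and $B$ has radius $p^s\ge1$, then
$$\|A_{X,B}f-\pi f\|_2^2\ll p^{3r-\vartheta s}\|f\|_2^2 .$$
\end{lemma}
\begin{proof}
We use property $(\tau)$ in the following form. Let $U$ be a positive definite rational quadratic space of dimension $n-1$, and let $T$ be a regular isotropic ternary subspace of $U\otimes\Q_p$. Consider the representation of $\Spin_T$ on the orthogonal complement of the constants in $L^2(\Spin_U(\Q)\backslash\Spin_U(\A))$. Then its $b$-th tensor power is tempered, for some $b$ independent of $U$ and $p$. See \cite[Section 4]{emmv}; for ternary $U$ this comes from the theorems of Jacquet--Langlands and Gelbart--Jacquet, and the general case reduces to it by the restriction principle of Burger and Sarnak \cite{cu}.

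By strong approximation each $H^+$-orbit in $\Omega$ is a quotient of such an adelic space. Put $f'=f-\pi f$. The translates of $f'$ under $SL_2(\Z_p)$ span a space of dimension at most $p^{3r}$, so by \cite{chh}
$$|(u_X(t)f',f')|\ll p^{3r}\max(1,|t|_p)^{-1/(2b)}\|f\|_2^2.$$
The mean of $(u_X(t)f',f')$ over $|t|_p\le p^s$ equals $\|A_{X,B}f'\|_2^2$, and the assertion follows.
\end{proof}

Define a representation $\rho$ of $SO_Q$ by $F(gx)=\rho(g)F(x)$. It is block diagonal, with one block for each degree. Its entries are integral polynomials in those of $g$, and they are bounded on $SO_Q(\R)$. Let $\cA$ be the module of integral $D\times D$ matrices of the same block shape, and $\cA_p=\cA\otimes\Z_p$. To a real or $p$-adic matrix $w$ of this shape we attach the function
$$w[g]=\sum_{i,l}w_{il}\rho_{il}(g).$$
Then $w[gh]=(h\cdot w)[g]$, where $h\cdot w$ arises by applying $\rho(h)$ to each row of $w$.

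\begin{lemma}\label{algebra}
\begin{enumerate}
\item If $p\le R^{1/(5n)}$ and $w\in\cA\otimes\Q_p$ is not in $\cA_p$, then $\{g\in Y\mid w[g]\in\Z_p\}$ has measure $O(VN^\eps/p)$.
\item Let $h\ge1$ and $w\in\cA_p$. Assume that $u_X(t)\cdot w\in\cA_p$ for all $X\in\cX$ and $|t|_p\le p^h$. Then every row of the block of degree $j$ of $w$ is congruent modulo $p^{2h}$ to a multiple of $F^{(j)}(x_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
i) The blocks of $\rho$ are absolutely irreducible and pairwise inequivalent, so their entries are linearly independent functions on $SO_Q$. This remains true modulo large $p$. If $w'$ is a primitive multiple of $w$ in $\cA_p$, the equation $w'[g]=0$ therefore defines a proper subvariety of bounded degree in the connected group $SO_Q$ over $\Z/p\Z$. It has $O(p^{\dim G-1})$ points. By Lemma \ref{linear} iii), a coset of $K(p)$ meets $Y$ in measure $O(VN^\eps p^{1-n-\dim H})$, and i) follows.

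ii) Let $v$ be such a row; all congruences are modulo $p^{2h}$. A polynomial of degree less than $p$ that is integral on $\Z_p$ has integral coefficients. Applied to $\rho(u_X(p^{-h}\tau))v$, which has degree $\le2d$ in $\tau$, this gives $X^2v\equiv0$ for $X\in\cX$. For each $T$ we thus have $X_+^2\exp(-aX_-)v\equiv0$ for $a=0,\dots,2d$, and hence
$$X_+^2v\equiv X_+^2X_-v\equiv X_+^2X_-^2v\equiv0 .$$
The weights of $\mathfrak{sl}_2$ that occur are even and at most $2d$ in absolute value. As $p$ is large, our module is a direct sum over $\Z_p$ of symmetric powers $\operatorname{Sym}^{2s}\Z_p^2$ with $s\le d$. In a summand with $s\ge1$ the first congruence kills all coordinates but the two of highest weight, and the other two congruences kill these. So $v$ is annihilated modulo $p^{2h}$ by every $\mathfrak{so}(T)$, and hence by $\mathfrak{so}(x_0^\perp\cap\Z_p^n)$.

The Casimir operator of this last Lie algebra acts semisimply on harmonic polynomials of degree $j$, with eigenvalues $s(s+n-3)$ for $0\le s\le j$. The eigenvalue $0$ is simple and the others are $p$-adic units. Therefore $v$ is congruent to an integral vector in the kernel, that is, on the line through $F^{(j)}(x_0)$. It remains to see that $F^{(j)}(x_0)$ is primitive. Choose $y\in x_0^\perp\cap\Z_p^n$ with $Q(y)=-N$. Then $\langle x_0+y,\cdot\rangle^j$ is harmonic and has the unit value $(2N)^j$ at $x_0$.
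\end{proof}

The next proposition shows that a large Weyl sum confines the numbers $\alpha_iF_l(x)$ to a very thin set. It is essential that $C_1$ does not depend on $h$.

\begin{proposition}\label{concentration}
There is $C_1=C_1(n,d)$ such that the following holds for every $\eps>0$ and all sufficiently large $N$. Let $N^\eps\le M\le R^{1/(300dn)}$ and $|E(\alpha)|\ge V/M$. Let $p\nmid N$ be a prime with $M^{45d}\le p\le2M^{45d}$, let $h\ge1$, and put $q=p^{2h}$.

Then there are a set $\cZ\subseteq S_N$ of at least $Vq^{1-n}p^{-C_1}$ vectors, all congruent modulo $q$, and a vector $x\in\cZ$, such that for all $x'\in\cZ$ and all $i$, with $j=j_i$,
\begin{equation}\label{thin}
\alpha_i\bigl(F^{(j)}(x')-F^{(j)}(x)\bigr)\in\Z F^{(j)}(x)+q\Z^{D_j}+[-1,1]^{D_j}.
\end{equation}
Here $D_j$ is the rank of $W_j$.
\end{proposition}
\begin{proof}
Since $N$ is large, we may assume that $Y$ and $\Omega$ have volume at most $MV$ and that $\Omega$ has at most $M$ orbits under $H^+$. For $w\in\cA\otimes\Q_p$ put
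$$\varphi_w(g)=e(\alpha\cdot F(gx_0))\,\psi_p(w[g])\quad(g\in Y),\qquad f_w=\varphi_w^\natural.$$
These functions are bounded and depend only on $w$ modulo $\cA_p$. For $w\in p^{-2d}\cA_p$ they are invariant under $K_H(p^{2d})$.

We first select generic points. Since $\int_\Omega\pi f_0=E(\alpha)$, we have
$$\int_Y|\pi f_0|\ge\Bigl|\int_\Omega f_0\,\overline{\pi f_0}\Bigr|=\|\pi f_0\|_2^2\ge\frac{|E(\alpha)|^2}{\vol\Omega}\ge VM^{-3}.$$
So $|\pi f_0|\ge M^{-5}$ on a subset of $Y$ of measure $\gg VM^{-3}$. Given $h_0\ge2d$, call a point $g$ of this subset \emph{generic} if its $H^+$-orbit has volume at least $VM^{-6}$ and
$$|A_{X,B}f_w(g)-\pi f_w(g)|\le M^{-6}$$
for all $X\in\cX$, all $w\in p^{-2d}\cA_p$, all $s\ge h_0$ and all balls $B\subseteq p^{-s}\Z_p$ of radius $p^{s-2d}$. The first condition excludes measure $O(VM^{-5})$. By Lemma \ref{ergodic} and Chebyshev's inequality the second excludes measure
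$$\ll VM^{13}p^{2dD^2+2d}\sum_{s\ge h_0}p^{6d-\vartheta(s-2d)}.$$
We fix $h_0=h_0(n,d)$ so that this is $O(VM^{-5})$ as well. The generic points then have measure at least $VM^{-4}$.

For $x\in S_N$ let $\Phi(x)\in\cA\otimes\R$ have the entries $\alpha_iF_l(x)$, for $j_i=j_l$. Thus $\alpha\cdot F(\gamma x)=\Phi(x)[\gamma]$ for $\gamma\in\Gamma$. There are $O((pq)^{\dim G})$ cosets of $K(pq)$, and each meets a fibre of $Y\to S_N$ in measure $O((pq)^{-\dim H})$. Hence one coset contains generic points above $\gg VM^{-4}(pq)^{1-n}$ different vectors. We sort these vectors by dividing the torus $(\cA\otimes\R)/p^{2dh_0}\cA$ into boxes of side at most $M^{-7}$. This yields a set $\cZ$ of the required size, with $C_1$ independent of $h$, on which $\Phi$ takes values in one box.

Fix $x\in\cZ$ and let $x'\in\cZ$. Then $x=gx_0$ and $x'=g'x_0$ with generic $g,g'$, and
$$g^{-1}g'\in K(p^{2h+1}),\qquad\Phi(x')-\Phi(x)=v+\theta,\qquad v\in p^{2dh_0}\cA,\quad|\theta|\le M^{-7}.$$
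Let $X\in\cX$, write $u=u_X$, and put $w(t)=u(-t)g^{-1}\cdot v$. We claim that
\begin{equation}\label{claim}
w(t)\in\cA_p\quad\text{for }|t|_p\le p^h.
\end{equation}

The operator $\Ad u(t)$ on the Lie algebra of $G$ is an integral polynomial of degree $2$ in $t$. Writing $g^{-1}g'$ as an exponential, we see that $u(-t)g^{-1}g'u(t)\in K$ for $|t|_p\le p^h$. For such $t$, the same $\gamma\in\Gamma$ thus satisfy $\gamma gu(t)\in K$ and $\gamma g'u(t)\in K$. For each of them
$$\alpha\cdot F(\gamma x')-\alpha\cdot F(\gamma x)=v[\gamma]+O(M^{-7}),$$
because $\rho(\gamma)$ is bounded as a real matrix. The number $v[\gamma]$ lies in $\Z[1/p]$, so
$$e(v[\gamma])=\psi_p(v[\gamma])=\psi_p\bigl(w(t)[\gamma gu(t)]\bigr).$$
Summation over $\gamma$ gives
\begin{equation}\label{compare}
f_0(g'u(t))=f_{w(t)}(gu(t))+O(M^{-7})\qquad(|t|_p\le p^h).
\end{equation}

The polynomial $w(t)$ has degree $\le2d$ and coefficients in $p^{2dh_0}\cA_p$, so it is integral for $|t|_p\le p^{h_0}$. Suppose that \eqref{claim} fails. Let $s$ be minimal such that $w(t)$ is not integral on all of $p^{-s}\Z_p$; then $h_0<s\le h$. Write $w(p^{-s}\tau)=\sum_{i\le2d}w_i\tau^i$. By minimality $p^iw_i\in\cA_p$ for all $i$, while $w_{i_0}\notin\cA_p$ for some $i_0\ge1$. In particular, on each ball $B\subseteq p^{-s}\Z_p$ of radius $p^{s-2d}$, the class of $w(t)$ is a constant element of $p^{-2d}\cA_p/\cA_p$. We average \eqref{compare} over each such $B$, use that $g$ and $g'$ are generic, and then average over the balls. The result is
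\begin{equation}\label{averaged}
\pi f_0(g')=\pi\bigl((\varphi_0\chi)^\natural\bigr)(g)+O(M^{-6}),\qquad\chi(y)=\int_{\Z_p}\psi_p\Bigl(\sum_iw_i[y]\tau^i\Bigr)d\tau .
\end{equation}
If $w_{i_0}[y]\notin\Z_p$, Hua's bound for complete sums \cite[Theorem 7.1]{vaughan} gives $\chi(y)\ll p^{-1/(3d)}\le M^{-15}$. By Lemma \ref{algebra} i) the remaining $y\in Y$ have measure $O(MV/p)$. Hence $\int_Y|\chi|\ll VM^{-14}$. The orbit of $g$ has volume at least $VM^{-6}$, so the first term on the right of \eqref{averaged} is $O(M^{-8})$. This contradicts $|\pi f_0(g')|\ge M^{-5}$ and proves \eqref{claim}.

Now Lemma \ref{algebra} ii) applies to $g^{-1}\cdot v$. Applying $\rho(g)$, we find that each row of degree $j$ of $v$ is congruent modulo $q$ to a multiple of $F^{(j)}(x)$. This gives \eqref{thin}.
\end{proof}

\begin{proposition}\label{weyl}
There is $C=C(n,d)\ge1$ such that the following holds for every $\eps>0$ and all sufficiently large $N$. If $M\ge N^\eps$ and $|E(\alpha)|\ge V/M$, there is a positive integer $q\le M^C$ with
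$$\|q\alpha_i\|\le M^CR^{-j_i}\qquad(1\le i\le D).$$
\end{proposition}
\begin{proof}
The assertion is trivial if $M^C\ge R^d$, so we may assume that $M$ is at most a small power of $N$, with exponent depending on $n$ and $d$. It suffices to find a denominator for each $i$ separately.

Let first $j=j_i\ge2$. Since $N$ has only boundedly many prime factors exceeding $M$, there is a prime $p$ as in Proposition \ref{concentration}. We apply that proposition with the least $h$ for which $q=p^{2h}\ge p^{C_1+2}$. Then $q\le M^{O(1)}$.

Fix integral linear forms $y_1,\dots,y_n$ in terms of which $Q$ is diagonal. The harmonic projection of a homogeneous polynomial $f$ has the form $f+\sum_{s\ge1}c_sQ^s\nabla^{2s}f$, where $c_s\in\Q$ and $\nabla^2$ is the Laplacian of $Q$. Choose a positive integer $c$ such that the projections $\Psi_1,\Psi_2,\Psi_3$ of
$$cy_1^j,\qquad cy_1^{j-1}y_2,\qquad cy_2^j$$
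lie in $W_j$. On $S_N$ they agree with polynomials $\Psi_1^*,\Psi_2^*,\Psi_3^*$ in $y_1,y_2$ alone, whose leading parts are these three different monomials. By \eqref{thin}, the points
$$\frac{\alpha_i}q\,\Psi^*\bigl(y_1(x'),y_2(x')\bigr)\in\R^3/\Z^3\qquad(x'\in\cZ)$$
lie in a union of $q$ cubes of side $O(1/q)$.

For $x'\in\cZ$ write $y_l(x')=y_l(x)+qz_l$, where $z_l\in\Z$, $|z_l|\le L$ and $L\asymp R/q$. By the divisor bound for binary forms, $z_1,\dots,z_{n-2}$ determine $x'$ up to at most $M$ possibilities. So at least $L^2q^{-1}p^{-C_1-1}$ different pairs $(z_1,z_2)$ occur, and one of the cubes receives at least $pL^2q^{-3}$ of them.

A product of Fej\'er kernels gives a nonnegative trigonometric polynomial that is $\ge1$ on this cube, with frequencies $O(q)$ and coefficients $O(q^{-3})$. We sum it over all pairs $(z_1,z_2)$. The constant term contributes only $O(L^2q^{-3})$. Hence there is $b\in\Z^3$ with $0<|b|\ll q$ and
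$$\Bigl|\sum_{|z_1|,|z_2|\le L}e\Bigl(\frac{\alpha_i}q\,b\cdot\Psi^*\bigl(y_1(x)+qz_1,\,y_2(x)+qz_2\bigr)\Bigr)\Bigr|\ge L^2q^{-3}.$$
We now use Weyl's inequality on a square, see \cite[Theorem 8.6]{gt}. It says that if such a sum with a phase of degree $j$ is at least $\lambda L^2$, and $L\ge\lambda^{-O(1)}$, then some positive integer $q'\ll\lambda^{-O(1)}$ satisfies $\|q'\beta\|\ll\lambda^{-O(1)}L^{-j}$ for all coefficients $\beta$ of degree $j$. Here these coefficients include the numbers $cq^{j-1}b_l\alpha_i$, so $\alpha_i$ has an approximation of the required kind.

It remains to treat $\xi=(\alpha_1,\dots,\alpha_n)$. By what has been shown, the expansion \eqref{expansion} applies to the part of the phase of degree $\ge2$, with some denominator $q_2$ and with $P\le M^{O(1)}$. Truncating it, we find $b\in\Z^n$ and $|\eta|\le M^{O(1)}$ with
$$|E_1(\xi+b/q_2+\eta/R)|\ge VM^{-O(1)}.$$
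Lemma \ref{linear} i) gives the required approximation to $\xi+b/q_2+\eta/R$, and hence to $\xi$.
\end{proof}

The local factors can be estimated by applying this global result to a different shell.

\begin{lemma}\label{decay}
Put $c=1/(4C)$. Uniformly in the admissible integer $N$, the prime $p$, $r\ge1$ and $a\in\Z^D\setminus p\Z^D$ one has
$$\nu_p(a/p^r)\ll p^{-cr},\qquad\nu_\infty(\beta)\ll(1+|\beta|)^{-c}.$$
\end{lemma}
\begin{proof}
We may assume that $q=p^r$ is large. Choose $N'\equiv N\bmod(2\Delta)^3q^2$ with $q^{40n}\le N'\ll q^{40n}$. Then $N'$ is admissible; we mark the objects belonging to it by a prime. At a point outside $q\Z_p^n$ the gradient of $Q$ has valuation less than $r+\ord_p\Delta$. By Hensel's lemma $\sigma_p$ and $\sigma_p'$ therefore give the same mass to every nonzero class modulo $q$. The zero class has mass $O(q^{2-n})$ for both. Hence $\nu_p(a/q)=\nu'_p(a/q)+O(q^{-2})$.

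For $\alpha=a/q$ and $M=q^{1/(2C)}$ the conclusion of Proposition \ref{weyl} for $N'$ is false, so $|E'(a/q)|<V'/M$. Lemma \ref{major} and $|S_{N'}|\gg V'N'^{-\eps}$ now give $\nu'_p(a/q)\ll q^{-c}$.

For large $|\beta|$ we argue in the same way. We take an admissible $N'$ with $|\beta|^{40n}\le N'\ll|\beta|^{40n}$, and put $\alpha_i=\beta_iR'^{-j_i}$ and $M=|\beta|^{1/(2C)}$.
\end{proof}

\begin{theorem}\label{main}
Let $n\ge4$ and $d\ge1$. There are $k_1$ and $\eta>0$, depending only on $n$ and $d$, such that for $k\ge k_1$ the local densities exist and
$$r_k(N,m)=|S_N|^kN^{-J/2}\Bigl(\delta_\infty(m_N)\prod_p\delta_p(m)+O(N^{-\eta})\Bigr)$$
for all sufficiently large admissible $N$, uniformly in $m\in\Z^D$.

The function $\delta_\infty$ and the product are bounded. There is $p_0=p_0(Q,d)$ such that $|\delta_p(m)-1|\le p^{-2}$ for all $p\ge p_0$.
\end{theorem}
\begin{proof}
We have $r_k(N,m)=\int E(\alpha)^ke(-\alpha\cdot m)\,d\alpha$, the integral being taken over $(\R/\Z)^D$. We put $k_1=\lceil2(D+3)/c\rceil$, so that $k\ge C(D+1)+1$. By Proposition \ref{weyl}, for $M\ge N^\eps$ the set where $|E|\ge V/M$ has measure $O(M^{C(D+1)}R^{-J})$. A dyadic decomposition gives
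\begin{equation}\label{moments}
\int_{|E|\le V/M}|E|^k\ll V^kR^{-J}M^{-1},\qquad\int|E|^k\ll V^kR^{-J}N^\eps .
\end{equation}

Put $P=N^{1/(40n(2D+1))}$. The major arcs consist of the $\alpha$ with $\alpha_i=a_i/q+\beta_iR^{-j_i}$, where $q\le P$, $\gcd(a,q)=1$ and $|\beta|\le P$. They are disjoint and have total measure $O(P^{2D+1}R^{-J})$, where $P^{2D+1}\le R^{1/20}$. Outside them $|E|<VP^{-1/C}$ by Proposition \ref{weyl}. By \eqref{moments} and Lemma \ref{major}, the quotient $r_k(N,m)R^J/|S_N|^k$ therefore equals, up to $O(N^{-\eta})$,
$$\sum_{q\le P}\ \sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}\Bigl(\prod_p\nu_p(a/q)\Bigr)^ke\Bigl(-\frac{a\cdot m}q\Bigr)\cdot\int_{|\beta|\le P}\nu_\infty(\beta)^ke(-\beta\cdot m_N)\,d\beta .$$
By Lemma \ref{decay} we have $\prod_p\nu_p(a/q)\ll q^{-c/2}$. So the completed series and integral converge absolutely and are bounded, and their tails are $O(1/P)$. By Fourier inversion the completed integral is $\delta_\infty(m_N)$, and the completed series is the product over $p$ of
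\begin{equation}\label{density}
\delta_p(m)=1+\sum_{r\ge1}\ \sum_{a\bmod p^r,\ p\nmid a}\nu_p(a/p^r)^k\,e(-a\cdot m/p^r).
\end{equation}
Finally choose $p_0$ such that $|\nu_p(a/p^r)|\le p^{-cr/2}$ whenever $p^r\ge p_0$. For $p\ge p_0$ we get $|\delta_p(m)-1|\le\sum_{r\ge1}p^{-3r}\le p^{-2}$.
\end{proof}

{\it Remark.}
\begin{enumerate}
\item The second estimate in \eqref{moments} is the analogue on a shell of Vinogradov's mean value theorem for many variables. For $2s\ge k_1$, the equation
$$F(x_1)+\dots+F(x_s)=F(x_{s+1})+\dots+F(x_{2s})$$
has $O(V^{2s}R^{-J}N^\eps)$ solutions in $S_N$. For admissible $N$ this is sharp up to $N^\eps$, by the Cauchy--Schwarz inequality.
\item Some condition like admissibility is needed. For the sum of four squares the shell $S_{4^a}$ has only $24$ points when $a\ge1$, and so it contains no design of large strength.
\item The proof says nothing about $n=3$, where $H$ is a torus and has no unipotent elements.
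\item We have not computed $C$ or $k_1$, and the values given by the proof are presumably far too large. In particular the results below do not supply the explicit bounds asked for in \cite[Problem 5.8]{mss}.
\end{enumerate}

\begin{corollary}\label{localglobal}
Let $k\ge k_1$ and fix a positive integer $b$. Let $\mathcal K\subseteq\R^D$ be a compact set of values taken by the map $(y_1,\dots,y_k)\mapsto\sum F(y_l)$ on $\{Q=1\}^k$ at points where it is submersive.

Then \eqref{system} has a solution in $\Lambda$ for all sufficiently large admissible $N$ and all $m\in\Z^D$ satisfying
\begin{enumerate}
\item $m_N\in\mathcal K$,
\item for each prime $p<p_0$, the system \eqref{system} has a solution over $\Z_p$ at which its Jacobian matrix has $k+D$ elementary divisors, all dividing $b$.
\end{enumerate}
\end{corollary}
\begin{proof}
The continuous function $\delta_\infty$ is positive on $\mathcal K$, hence bounded from below there. Let $p<p_0$ and $r=\ord_pb+1$. Consider the residue class modulo $p^r$ of the given solution. By Hensel's lemma, the $k+D$ polynomials in \eqref{system} map the Haar measure on this class to a uniform measure on a coset of an open subgroup. Hence $\sigma_p(\Z_p^n)^k\delta_p(m)\ge p^{-rnk}$. The main term in Theorem \ref{main} is thus bounded from below.
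\end{proof}

For $m=0$ the local conditions reduce to a divisibility condition on $k$. The real place is treated by a local limit theorem, as in the work of Kuperberg, Lovett and Peled \cite{klp} on combinatorial designs.

\begin{corollary}\label{designs}
There is $k_0=k_0(Q,d)$ such that the following holds for every positive multiple $k$ of $k_0$. For all sufficiently large admissible $N$, the shell $S_N$ contains a $d$-design with exactly $k$ points. The number of these designs is $\asymp|S_N|^kN^{-J/2}$.
\end{corollary}
\begin{proof}
Under $\mu_\infty$ the vector $F$ is bounded, has mean zero and has nonsingular covariance. By Lemma \ref{decay} a power of its characteristic function is integrable. The local central limit theorem gives $\delta_\infty(0)>0$ for all large $k$.

Let $p<p_0$ and fix a power $q=p^{r_0}\ge p_0$. The terms with $r\le r_0$ in \eqref{density} add up to $q^D$ times a probability, and
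$$\delta_p(0)\ge q^D\mu_p^k\{F(x_1)+\dots+F(x_k)\equiv0\bmod q\}-\sum_{r>r_0}p^{r(D-ck/2)}.$$
Suppose that $q\mid k$, and divide the $k$ vectors into $q$ groups of equal size. The sums of $F$ over the groups are independent and identically distributed in $(\Z/q\Z)^D$. By H\"older's inequality they are all equal with probability at least $q^{-D(q-1)}$, and in that case their total is $0$ modulo $q$. This bound is independent of $k$ and $N$, while the subtracted series tends to $0$ as $k$ grows.

We take for $k_0\ge k_1+2$ a sufficiently large multiple of these finitely many $q$. Theorem \ref{main} then gives $r_k(N,0)\asymp|S_N|^kR^{-J}$. By \eqref{moments} the number of solutions with $x_1=x_2$ is
$$\int E(2\alpha)E(\alpha)^{k-2}\,d\alpha\ll V^{k-1}R^{-J}N^\eps .$$
So almost all solutions consist of $k$ distinct vectors.
\end{proof}

A divisibility condition cannot be avoided: for a sum of squares, an odd number of vectors of odd norm never has sum $0$. We end with the statement for the ordinary sphere, which needs none of the notation above.

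\begin{theorem}
Let $n\ge4$ and $d\ge1$. There are integers $k$ and $N_0$ with the following property. Let $N\ge N_0$, and assume $8\nmid N$ if $n=4$. Then there are distinct vectors $x_1,\dots,x_k\in\Z^n$ of Euclidean length $\sqrt N$ such that
$$\frac1k\sum_{l=1}^kf\bigl(x_l/\sqrt N\bigr)=\int_{S^{n-1}}f\,d\mu$$
for all polynomials $f$ of degree $\le d$, where $\mu$ is the rotation invariant probability measure.

In particular, for every sufficiently large $q$ (with $4\nmid q$ if $n=4$) the unit sphere carries a $d$-design of $k$ points with all coordinates in $\frac1q\Z$.
\end{theorem}
\begin{proof}
By Corollary \ref{designs} it suffices to check admissibility at $2$. Sums of three squares represent all residues modulo $8$ except $7$, and sums of four squares represent all residues. Under our assumption $N$ is therefore the sum of $n-1$ squares and an integer congruent to $1$ modulo $8$. That integer is the square of a $2$-adic unit.
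\end{proof}

\end{document}
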